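# Exponentially weak instability of gravity–capillary solitary waves with weak surface tension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that small solitary water waves of elevation are linearly unstable when the Bond number is slightly less than $1/3$. For all Bond numbers in $(0,1/3)$ outside a discrete set, exactly one of the two symmetric wave-packet solitary waves is unstable. The analysis uses a two-scale equation truncated in Fourier space, a positive formula for a Stokes constant, and a Lyapunov–Schmidt reduction. We obtain the leading asymptotics of the exponentially small growth rate, both for the Euler equations and for the fifth-order Korteweg–de Vries equation.

## 1 Introduction

Solitary waves with decaying oscillatory tails bifurcate from the minimum of the phase speed in many dispersive systems. The classical example is two-dimensional irrotational water with weak surface tension. We set the depth and gravity to one, and denote by $b\in(0,1/3)$ the Bond number, by $\eta$ the surface elevation, and by $q$ the $x$-derivative of the velocity potential on the surface. The Euler equations take the form
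$$
\partial_t(\eta,q)=\mathcal J\nabla H,\qquad \mathcal J=-\partial_x\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
H=\int\Big(\tfrac12q\,\mathcal K(\eta)^{-1}q+\tfrac12\eta^2+b\big(\sqrt{1+\eta_x^2}-1\big)\Big)dx .
$$
Here $\langle f,\mathcal K(\eta)f\rangle$ is the Dirichlet integral of the harmonic function in the fluid that equals $f$ on the surface and vanishes on the bottom. The usual Dirichlet–Neumann operator is $-\partial_x\mathcal K^{-1}\partial_x$.

Solitary waves of speed $c$ are critical points of $H-c\langle\eta,q\rangle$. Completing the square, we find that $q=c\mathcal K(\eta)\eta$ and that $\eta$ is a critical point of
$$
J(\eta)=\int\Big(\tfrac12\eta^2+b\big(\sqrt{1+\eta_x^2}-1\big)\Big)dx-\tfrac{c^2}{2}\langle\eta,\mathcal K(\eta)\eta\rangle .
$$
Linearization about a solitary wave in its own frame gives the spectral stability problem
$$
\mathcal J\mathcal HZ=\lambda Z,\qquad \langle\mathcal HZ,Z\rangle=\langle Lz_1,z_1\rangle+\langle\mathcal K^{-1}(z_2-Tz_1),z_2-Tz_1\rangle . \tag{1}
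$$
Here $Z=(z_1,z_2)$ belongs to the energy space $X=H^1\times H^{-1/2}$, $L=J''(\eta)$, and $T$ is the derivative of $\eta\mapsto c\mathcal K(\eta)\eta$.

Iooss and Kirchgässner [9] constructed two symmetric solitary waves, one of elevation and one of depression (see also [10]). They differ by the phase of the carrier wave relative to the envelope. This phase is a neutral direction at every algebraic order in the amplitude, so no power series can decide which wave is stable. This is the question we study.

Three lines of earlier work bear on it. First, Calvo, Yang and Akylas [4] used formal exponential asymptotics for the fifth-order Korteweg–de Vries (KdV) equation. They predicted that the elevation wave has an exponentially small unstable eigenvalue and that the depression wave is stable. Computations for the Euler equations in deep water show the same selection [3, 11].

Second, Buffoni [2] and Groves and Wahlén [8] proved conditional stability of the set of constrained energy minimizers. These results do not identify the minimizers and do not give instability.

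Finally, Gaivão and Gelfreich [5] studied the corresponding splitting of separatrices in four-dimensional analytic Hamiltonian systems, with proofs in Gaivão's thesis and a numerical evaluation of the Stokes constant. This theory does not apply to water waves, whose centre-manifold reduction is only finitely smooth. To our knowledge, neither wave has been proved to be unstable for (1) at any Bond number.

We follow Yang and Akylas [13] in computing exponentially small terms from a Volterra equation in the wave number. We use the variational form of Melnikov's method [1] and the standard count of unstable eigenvalues by negative directions of the energy [7]. Positivity has been used before to show that a Stokes constant is nonzero, for instance in [6].

Section 2 states the results. Section 3 proves the main theorem. Section 4 determines the sign of the Stokes constant and treats the fifth-order KdV equation. Section 5 lists what remains open.

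## 2 Main results

The symbol of $\mathcal K(0)$ is
$$K(k)=k\coth k=1+\sum_{j\ge1}\frac{2k^2}{k^2+\pi^2j^2},$$
a strictly concave function of $k^2$. Hence for every $\kappa>0$ there is a unique pair $(b,c_0)$, $c_0>0$, such that $m_0(k)=1+bk^2-c_0^2K(k)$ has double zeros at $\pm\kappa$, and $m_0>0$ elsewhere. The map $\kappa\mapsto b$ is a decreasing analytic diffeomorphism from $(0,\infty)$ onto $(0,1/3)$. Writing $K_\kappa=K(\kappa)$, we introduce the small parameter $\epsilon$ by
$$
c^2=c_0^2-\frac{\sigma\epsilon^2}{K_\kappa},\qquad \sigma=\tfrac12\kappa^2m_0''(\kappa).
$$
The symbol $m(k)=1+bk^2-c^2K(k)$ of $J''(0)$ then satisfies $m(\kappa+\kappa\zeta)\approx\sigma(\epsilon^2+\zeta^2)$.

With $\mathcal K_0=\mathcal K(0)$, the cubic and quartic terms of $\langle\eta,\mathcal K(\eta)\eta\rangle$ are
$$
\int\eta\big(\eta_x^2-(\mathcal K_0\eta)^2\big)dx,\qquad \int\big(\eta^2\eta_{xx}\mathcal K_0\eta+\eta\,\mathcal K_0\eta\;\mathcal K_0(\eta\mathcal K_0\eta)\big)dx .
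$$
We insert the Stokes expansion $s\cos\kappa x+s_0+s_2\cos2\kappa x$ in the density of $J$ at $c=c_0$, average, and eliminate $s_0$ and $s_2$. The result is $-Qs^4$ at leading order, where
$$
Q=\frac{3b\kappa^4}{64}+\frac{c_0^2K_\kappa(K_\kappa^2-2\kappa^2+2K_\kappa)}{16}+\frac{c_0^4(3K_\kappa^2-\kappa^2)^2}{64\,m_0(2\kappa)}+\frac{c_0^4(K_\kappa^2-\kappa^2+2K_\kappa)^2}{32\,m_0(0)} .
$$
This coefficient is positive, as is well known. Indeed, put $y=\kappa^2/K_\kappa^2<1$. Since $2b\kappa^2=c_0^2\kappa K'(\kappa)<c_0^2K_\kappa$, we have $m_0(2\kappa)\le c_0^2K_\kappa(\frac32-y)$. Since $(3-y)^2\ge6-4y$, the third term is at least $c_0^2K_\kappa^3/16$, which outweighs any negative part of the second.

We set $A=\sqrt{\sigma/4Q}$ and $\|\eta\|_W=\int\langle k\rangle|\hat\eta(k)|dk$, where $\langle k\rangle=(1+|k|^2)^{1/2}$ and $\eta=\int\hat\eta e^{ikx}dk$.

**Theorem 1.** *Let $b\in(0,1/3)$. For small $\epsilon>0$ and each sign, there is a unique even solitary wave $\eta^\pm\in H^2(\mathbb R)$ with*
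$$
\|\eta^\pm\mp A\epsilon\,{\rm sech}(\epsilon\kappa x)\cos\kappa x\|_W=o(\epsilon). \tag{2}
$$
*There is a real-analytic function $\Theta$ on $(0,1/3)$ with the following property. If $\Theta(b)>0$ and $\epsilon$ is small, then problem (1) for the elevation wave $\eta^+$ has exactly one eigenvalue with ${\rm Re}\,\lambda>0$. This eigenvalue is real and simple, and*
$$
\lambda\sim\frac{2\sqrt{Q\kappa^3|\Theta(b)|}}{c_0K_\kappa}\;\epsilon^{-1/2}e^{-\pi/(4\epsilon)}\qquad\text{as }\epsilon\to0. \tag{3}
$$
*The depression wave $\eta^-$ has no such eigenvalue. If $\Theta(b)<0$, the roles of the two waves are exchanged.*

**Proposition 1.** *There is $b_0<1/3$ such that $\Theta>0$ on $(b_0,1/3)$. Consequently, the zeros of $\Theta$ have no accumulation point in $(0,1/3]$.*

**Proposition 2.** *Consider the fifth-order KdV equation, normalized as*
$$u_t=\partial_x\big[\tfrac1{45}(\partial_x^2+1)^2u-\tfrac32u^2\big],$$
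*where $-u$ is the elevation. Of its two even wave-packet solitary waves of speed $4\epsilon^2/45$, the elevation wave has exactly one unstable eigenvalue for small $\epsilon$. It satisfies $\lambda\sim C_0\epsilon^{-1/2}e^{-\pi/(4\epsilon)}$ with $C_0>0$. The depression wave has none.*

The waves in (2) are those of [9]. Proposition 2 proves the prediction of [4], and Theorem 1 with Proposition 1 proves it for the Euler equations near $b=1/3$.

## 3 Proof of Theorem 1

Throughout, $a=\pi/(2\epsilon)$ and $\delta=e^{-2a/3}$. The letter $C$ and the sign $\lesssim$ involve constants independent of $\epsilon$. The plan is to build an approximate wave for every phase $\phi$, with residual $O(\delta)$. Its energy varies with $\phi$ by $O(e^{-a})$. Since $\delta^2\ll e^{-a}$, the approximation is accurate enough to capture this variation.

We begin with the symbols of $J$. The substitution $y=-1+(1+\eta)s$ for the vertical coordinate turns the Dirichlet integral into $\langle\nabla\Psi,(1+\mathsf A)\nabla\Psi\rangle$ on a flat strip. Here $\mathsf A$ is a matrix power series in $(\eta,\eta_x)$ without constant term. Let $\Psi_0$ be the flat harmonic extension of $f$, and let $\Pi$ be the orthogonal projection onto gradients of functions vanishing on both sides of the strip. Minimization gives
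$$
\langle f,\mathcal K(\eta)f\rangle=\|\nabla\Psi_0\|^2+\langle\nabla\Psi_0,\mathsf A(1+\Pi\mathsf A)^{-1}\nabla\Psi_0\rangle .
$$
The operator $\Pi$ is a Fourier multiplier in $x$ with values in bounded operators on $L^2(0,1)^2$. It is holomorphic near the real axis and bounded in a double sector around it. Therefore the term of degree $d$ in $\eta$ has an analytic symbol bounded by
$$C^{d+1}\langle k\rangle^{1/2}\langle k'\rangle^{1/2}\textstyle\prod_{i=1}^d\langle k_i\rangle, \tag{4}$$
where $k,k'$ are the frequencies of $f$ and $k_i$ are those of $\eta$. In particular, $J':H^2\to L^2$ is analytic near zero. The operators $L:H^1\to H^{-1}$, $T:H^1\to H^{-1/2}$ and $\mathcal K:H^{1/2}\to H^{-1/2}$ differ from their values at $\eta=0$ by $O(\|\eta\|_W)$.

To include the limit $b\to1/3$, we put $\eta(x)=-\kappa^4u(\kappa x)$ and $F(u)=\kappa^{-11}J(\eta)$. Then
$$
F(u)=\tfrac12\langle p(D)u,u\rangle-2\pi\sum_{d\ge3}\int_{\sum\xi_i=0}t_d(\xi)\prod\hat u(\xi_i),\qquad |t_d|\le C^d\prod\langle\kappa\xi_i\rangle,
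$$
where the $t_d$ are real and even, and
$$
p(\xi)=(\xi^2-1)^2r(\xi)+4r(1)\epsilon^2\frac{K(\kappa\xi)}{K_\kappa},\qquad r(\xi)=\sum_{j\ge1}\frac{2c_0^2\pi^2j^2}{(\kappa^2+\pi^2j^2)^2(\kappa^2\xi^2+\pi^2j^2)} .
$$
All symbols are continuous at $\kappa=0$, where $r=1/45$ and the nonlinear part of $F$ is $-\frac12\int u^3$. We let $\kappa$ range over a bounded subset of $[0,\infty)$ and write $F'(u)=p(D)u-N(u)$.

We look for $u$ in the two-scale form
$$u_\phi(x)=\sum_ne^{in(x+\phi)}\int U_n(\zeta)e^{i\zeta x}d\zeta,\qquad U_{-n}(-\zeta)=U_n(\zeta).$$
The nonlinearity acts on $U$ by convolution over $\mathbb Z\times\mathbb R$, with symbols evaluated at $\xi=n+\zeta$. With $\chi$ the indicator function of $[-\frac23,\frac23]$, we solve the truncated equation
$$
p(n+\zeta)U_n=\chi\,N(U)_n . \tag{5}
$$

For $n\ne\pm1$ and $|\zeta|\le2/3$ we have $|p(\xi)|\gtrsim\langle\kappa\xi\rangle^2$. Iterating (5) therefore expresses these modes as power series in $U_{\pm1}$. The term of degree $d$ is a $d$-linear convolution with kernel bounded by $C^d$. Indeed, it is a sum over at most $C^d$ trees, and each inner edge carries the bounded factor $\langle\kappa\xi\rangle^2/p$. We call such an expansion a *bounded series*. Powers of $n$ and $\xi$ can be absorbed in its kernels, since $|n|\le d$ and $|\xi|\le2d$.

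What remains is one equation on $|\zeta|\le2/3$:
$$
(\epsilon^2+\zeta^2)U_1(\zeta)=\int_{\sum\zeta_i=\zeta}\Gamma\,U_1(\zeta_1)U_1(\zeta_2)U_{-1}(\zeta_3)+\text{a bounded series of degrees}\ge5. \tag{6}
$$
We include the factors $\chi(\zeta_i)$ in $\Gamma$. Taylor's formula gives
$$\Gamma=\gamma+\Gamma_1+O\big(\epsilon^2+\textstyle\sum\zeta_i^2\big),$$
where $\Gamma_1=O(\sum|\zeta_i|)$ is odd in $(\zeta_1,\zeta_2,\zeta_3)$. The constant $\gamma=32\kappa^8Q/\sigma$ is positive, also at $\kappa=0$. The function $S=(2\gamma)^{-1/2}{\rm sech}(a\zeta)$ solves $(\epsilon^2+\zeta^2)S=\gamma S*S*S$, and $\gamma S*S=\zeta/\sinh(a\zeta)$.

For a large number $M$ and $\epsilon\le1/(2M)$, we define
$$
w_s=(\epsilon+|\zeta|)^se^{-(a-M)|\zeta|},\qquad \|V\|_*=\max\Big(\sup\frac{|V^e|}{w_{3/2}},\ \sup\frac{|V^o|}{w_{3/4}}\Big),
$$
where $V^e$ and $V^o$ are the even and odd parts of $V$.

**Lemma 1.** *For large $M$ and small $\epsilon$, equation (6) has a real solution $U_1=\chi(S+V)$ with $\|V\|_*\le CM^{-1/4}$, where $C$ does not depend on $M$.*

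*Proof.* Let $w_s^0$ denote the weight with $M=0$. For $0\le s,t\le4$, uniformly in $M$,
$$
w_s*w_t\lesssim w_{s+t+1},\qquad w^0_{s+t}\lesssim M^{-t}w_s,\qquad w_s*|f|\lesssim\|e^{(a-M)|\zeta|}f\|_{L^1}w_s . \tag{7}
$$
The first bound also holds for $w^0$. It follows by splitting the convolution integral at $0$ and $\zeta$. The last bound holds because $w_s$ is comparable to $(4\epsilon+|\zeta|)^se^{-(a-M)|\zeta|}$, whose logarithmic derivative is at most $a-M$ in modulus.

For $V$ supported in $[-\frac23,\frac23]$, we write (6) as
$$
V-\frac{\chi\,\gamma S*S*(3V^e+V^o)}{\epsilon^2+\zeta^2}=\frac{\chi\,\mathcal R(V)}{\epsilon^2+\zeta^2}. \tag{8}
$$
We first invert the left side. In the variable $k=\zeta/\epsilon$, and without the cutoff, it is $1-\mathcal T$, where
$$\mathcal Tf=\frac{\nu\,h*f}{1+k^2},\qquad h(k)=\frac{k}{2\sinh(\pi k/2)} .$$
Here $\nu=6$ on even functions and $\nu=2$ on odd functions. Up to the factor $1+k^2$, these are the Fourier transforms of
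$$L_+=-\partial^2+1-6\,{\rm sech}^2,\qquad L_-=-\partial^2+1-2\,{\rm sech}^2 .$$
Their kernels are spanned by ${\rm sech}'$ and ${\rm sech}$ respectively, $L_+$ has one negative eigenvalue, and $L_-\ge0$ [12]. So $1-\mathcal T$ is invertible on $L^2$. Since $\mathcal T$ is compact, the truncated operators are uniformly invertible on $L^2$ for small $\epsilon$.

The weights have the form $w=(1+|k|)^se^{-\beta|k|}$ with $1\le\beta\le\pi/2$. Since $h\le(1+|k|)e^{-\beta|k|}$, we have, uniformly in $\beta$,
$$
\limsup_{|k|\to\infty}\frac{\mathcal Tw}{w}\le\frac{\nu}{(s+1)(s+2)}=\begin{cases}24/35,&\nu=6,\ s=3/2,\\ 32/77,&\nu=2,\ s=3/4.\end{cases} \tag{9}
$$
Thus on $|k|\ge k_0$, with $k_0$ large, $\mathcal T$ is a contraction both in the weighted norm and in $L^\infty$. On $|k|\le k_0$ the solution is controlled by its $L^2$ norm. Hence the left side of (8) has a uniformly bounded inverse for $\|\cdot\|_*$.

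It remains to bound the even part of $\mathcal R$ by $w_{7/2}$ and the odd part by $w_{11/4}$. Let $\|V\|_*\le\rho$, where $M^{-1/4}\le\rho\ll1$. We apply (7) with $|S|\lesssim w_0^0$ and $|V|\lesssim\rho w_{3/4}$.

- The term $\Gamma_1SSS$ is odd and is $\lesssim w_3^0\lesssim M^{-1/4}w_{11/4}$. The other cubic term without $V$ is $\lesssim w_4^0\lesssim M^{-1/2}w_{7/2}$.
- Cubic terms with one factor $V$ have kernel $\Gamma-\gamma$. They are $\lesssim\rho(w_{7/4}*w_1^0+w_{3/4}*w_2^0)\lesssim M^{-1/4}\rho\,w_{7/2}$.
- Cubic terms with at least two factors $V$ are $\lesssim\rho^2w_{3/4}*w_{3/4}*w_0\lesssim\rho^2w_{7/2}$.
- In a term of degree $d\ge5$, four factors give $w_3^0+\rho w_{15/4}\lesssim\rho w_{11/4}$ on their bounded support. A fifth factor gives $\rho w_{15/4}$. Each further factor contributes $\|e^{(a-M)|\zeta|}U_{\pm1}\|_{L^1}\lesssim\rho$, so the series converges.

The same estimates give
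$$|\mathcal R(V)-\mathcal R(V')|\lesssim\rho\|V-V'\|_*w_{7/2}. \tag{10}$$
Thus (8) is a contraction on the ball of radius $\rho=CM^{-1/4}$. $\square$

We now fix $M$. By (7), every bounded series of degrees at least two is $O(w_1)$. The residual $F'(u_\phi)$ has the two-scale profile $-(1-\chi)N(U)$. Hence
$$
\|\partial_\phi^jF'(u_\phi)\|_{L^2}\lesssim\delta,\qquad j=0,1,2. \tag{11}
$$

**Lemma 2.** *There is a function $\theta$, continuous on $[0,\infty)$ and analytic on $(0,\infty)$, such that*
$$\partial_\phi^2F(u_\phi)=e^{-a}\big(2\theta(\kappa)\cos\phi+o(1)\big)\qquad\text{as }\epsilon\to0.$$

*Proof.* The density of $F$ is a bounded series. Integration in $x$ gives $F(u_\phi)=F_0+2\sum_{n\ge1}F_n\cos n\phi$, where $F_n$ is $2\pi$ times the component of the density with harmonic $-n$, evaluated at $\zeta=n$. Thus $|F_n|\lesssim ne^{-(a-M)n}$, and only $F_1$ matters. Exponentials pass through convolutions, so $e^aF_1$ is the same series evaluated on $e^{a\zeta}U_{\pm1}$.

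We claim that $e^{a\zeta}U_{\pm1}$ converge pointwise for $\zeta\neq0$ as $(\epsilon,\kappa)\to(0,\kappa_0)$. They are uniformly bounded and tend to zero for $\zeta<0$. For $\zeta>0$ we have $e^{a\zeta}S\to\sqrt{2/\gamma}$ and $e^{a\zeta}\gamma S*S\to2\zeta$.

Take two sequences of parameters tending to $(0,\kappa_0)$. Let $D^e(\zeta)$ and $D^o(\zeta)$ be the upper limits of the moduli of the differences of the corresponding functions $e^{a\zeta}V^e$ and $e^{a\zeta}V^o$. By Lemma 1,
$$\mathcal D=\sup_{0<\zeta\le2/3}e^{-M\zeta}\max\big(\zeta^{-3/2}D^e,\ \zeta^{-3/4}D^o\big)<\infty .$$
We subtract the two copies of (8), multiplied by $e^{a\zeta}$, and apply Fatou's lemma. The kernels converge pointwise and the tails of the series are uniformly small. So only terms containing a difference of the $V$'s survive.

The linear terms become $\nu\zeta^{-2}\int_0^\zeta(\zeta-\zeta')D^{e,o}(\zeta')d\zeta'$, which produce the constants in (9). The other terms obey (10) with $\epsilon=0$. Hence $\mathcal D\le(\frac{24}{35}+CM^{-1/4})\mathcal D$, so $\mathcal D=0$ for large $M$. This proves the claim.

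By dominated convergence, $e^aF_1$ has a limit, which we call $-\theta(\kappa_0)$. The convergence is joint in $(\epsilon,\kappa)$, so $\theta$ is continuous. For complex $\kappa$ near $\kappa_0>0$, the symbols are holomorphic and obey the same bounds. The contraction in Lemma 1 then makes $e^aF_1$ holomorphic in $\kappa$ and uniformly bounded. Vitali's theorem shows that $\theta$ is analytic. $\square$

We define $\Theta(b)=2\kappa^{11}\theta(\kappa)$, fix $b$, and return to the original variables. The approximate waves are $\eta_\phi(x)=-\kappa^4u_\phi(\kappa x)$. For $\phi\in\{0,\pi\}$ they are even, with leading part
$$\eta^0=-A\epsilon\,{\rm sech}(\epsilon\kappa x)\cos(\kappa x+\phi).$$
Write $J'(\eta)=m(D)\eta-\sum_{d\ge2}\mathcal N_d(\eta)$, and let $P$ be the Fourier projection onto $||k|-\kappa|\le\kappa/4$. By Lemma 1, these two functions $\eta_\phi$ satisfy
$$
\|P\eta-\eta^0\|_W=o(\epsilon),\qquad\big\|(1-P)\big(\eta-m(D)^{-1}\mathcal N_2(\eta^0)\big)\big\|_W=o(\epsilon^2). \tag{12}
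$$

**Lemma 3.** *Let $\eta$ be even and satisfy (12), and let $L=J''(\eta)$.*

1. *On even functions, $L$ has exactly one negative eigenvalue, and $L^{-1}:H^{-1}\to H^1$ has norm $O(\epsilon^{-2})$.*
2. *On a subspace of codimension two in the odd functions, $\langle Lz,z\rangle\gtrsim\epsilon^2\|z\|_{H^1}^2$.*
3. *Let $h_1,h_2$ be even, with $\|h_i\|_{H^{-1}}=O(\epsilon^{-1/2})$. Suppose that $Ph_i={\rm Re}(\psi_i(\epsilon\kappa x)e^{i\kappa x})+o(\epsilon^{-1/2})$ in $L^2$, with fixed $\psi_i\in L^2$. Then*
$$
2\sigma\kappa\epsilon^3\langle L^{-1}h_1,h_2\rangle\to\langle L_+^{-1}{\rm Re}\,\psi_1,{\rm Re}\,\psi_2\rangle+\langle L_-^{-1}{\rm Im}\,\psi_1,{\rm Im}\,\psi_2\rangle .
$$

*Proof.* On the range of $1-P$, the form $L$ is uniformly coercive in $H^1$. The off-diagonal blocks are $O(\epsilon)$, and $P\mathcal N_2'(P\eta)P=0$ by the Fourier supports. The Schur complement on the range of $P$ is therefore
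$$
Pm-P\big[\mathcal N_2'((1-P)\eta)+\mathcal N_3'(\eta)+\mathcal N_2'(\eta)(1-P)m^{-1}\mathcal N_2'(\eta)\big]P+O(\epsilon^3).
$$
By (12), we may replace $\eta$ by its leading terms at a cost $o(\epsilon^2)$.

We write elements of the range of $P$ as ${\rm Re}(\psi(\epsilon\kappa x)e^{i\kappa x})$ and divide by $\sigma\epsilon^2$. Then $m$ becomes a multiplier comparable to $1+k^2$, and converges to it locally uniformly. The bracket becomes an integral operator on $\hat\psi$ with kernel dominated by $Ce^{-||k|-|k'||}$. Its pointwise limit is found by freezing the symbols at the harmonics. This gives the derivative of the cubic term in the Stokes expansion, namely $\psi\mapsto2\,{\rm sech}^2(2\psi+\bar\psi)$. After multiplication by $\langle k\rangle^{-1}$ on both sides, the convergence holds in Hilbert–Schmidt norm.

The limit operator is thus $L_+$ on ${\rm Re}\,\psi$ and $L_-$ on ${\rm Im}\,\psi$. Even functions correspond to even ${\rm Re}\,\psi$ and odd ${\rm Im}\,\psi$, and odd functions to the opposite parities. All three assertions follow from the spectra of $L_\pm$. $\square$

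*Proof of Theorem 1.* **Step 1: the exact waves.** Let $\phi\in\{0,\pi\}$. The operator $J''(\eta_\phi)-m:H^2\to L^2$ is small. By Lemma 3, the inverse of $J''(\eta_\phi)$ on even functions is therefore $O(\epsilon^{-2})$ from $L^2$ to $H^2$. By (11), the contraction principle gives an even solution $\eta_*=\eta_\phi+z$ with $\|z\|_{H^2}\lesssim\epsilon^{-2}\delta$. It is $\eta^-$ for $\phi=0$ and $\eta^+$ for $\phi=\pi$.

Any even solution satisfying (2) also satisfies (12), as we see by applying $1-P$ to the equation. The proof of Lemma 3 applies to the average of $J''$ along the segment between two such solutions. This average is then invertible on even functions, which proves uniqueness.

**Step 2: the small eigenvalue of $L$.** From now on $L=J''(\eta_*)$. Let dots denote $\phi$-derivatives, and put $R=J'(\eta_\phi)$ and $L_\phi=J''(\eta_\phi)$. We have
$$\ddot R=L_\phi\ddot\eta_\phi+J'''[\dot\eta_\phi,\dot\eta_\phi],\qquad L_\phi z=-R+O(\epsilon^{-C}\delta^2).$$
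Up to errors $O(\epsilon^{-C}\delta^2)$, it follows that
$$
\langle L\dot\eta_\phi,\dot\eta_\phi\rangle=\langle L_\phi\dot\eta_\phi,\dot\eta_\phi\rangle+\langle\ddot R-L_\phi\ddot\eta_\phi,z\rangle=\langle L_\phi\dot\eta_\phi,\dot\eta_\phi\rangle+\langle R,\ddot\eta_\phi\rangle=\partial_\phi^2J(\eta_\phi).
$$

Let $q_*=c\mathcal K(\eta_*)\eta_*$ and $Z_0=\kappa^{-1}\partial_x(\eta_*,q_*)$, so that $\mathcal HZ_0=0$. Let $Y$ be the vector $\partial_\phi(\eta_\phi,c\mathcal K(\eta_\phi)\eta_\phi)$ with the frequencies $|k|<\kappa/3$ removed. Only the harmonics $n\neq0$ depend on $\phi$, and at these frequencies they have $|\zeta|>2/3$. So the removal leaves the first component unchanged and changes the second by $O(\delta)$. Both $Z_0$ and $Y$ are odd. By (11) and Lemma 2,
$$
\|\mathcal HY\|_{X^*}\lesssim\epsilon^{-C}\delta,\qquad j:=\langle\mathcal HY,Y\rangle=e^{-a}\big(\Theta\cos\phi+o(1)\big). \tag{13}
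$$

The first components of $Z_0$ and $Y$ span a plane on which $L$ is exponentially small. By Lemma 3, this plane is exponentially close to the spectral subspace for the two lowest odd eigenvalues. Let $X'$ consist of the odd vectors whose first component is $L^2$-orthogonal to this plane. Then
$$\langle\mathcal HZ,Z\rangle\gtrsim\epsilon^2\|Z\|_X^2\quad\text{on }X'. \tag{14}$$
The Schur complement of $\mathcal H$ in the basis $(Z_0,Y)$ is ${\rm diag}(0,j+O(\epsilon^{-C}\delta^2))$. If $\Theta\ne0$, we conclude that $\ker\mathcal H={\rm span}\,Z_0$. The Morse index of $\mathcal H$ is one if $j>0$ and two if $j<0$.

**Step 3: the effective masses.** By (1) and Lemma 3, $\mathcal H$ is invertible on even vectors. On the space $\mathcal X$ of odd $Z\in X$ with $\mathcal J^{-1}Z\in X^*$, we define
$$\mu(Z,Z')=\langle\mathcal H^{-1}\mathcal J^{-1}Z,\mathcal J^{-1}Z'\rangle .$$
Write $\mathcal J^{-1}Z=(f,g)$ and $h=f+T^*g$. Then
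$$
\mathcal H^{-1}(f,g)=(L^{-1}h,\ TL^{-1}h+\mathcal Kg),\qquad\mu(Z,Z)=\langle L^{-1}h,h\rangle+\langle\mathcal Kg,g\rangle . \tag{15}
$$

The vectors $Y$ and $Y'=Z_0-Y$ belong to $\mathcal X$. They are the derivatives of the wave with respect to the carrier phase and the envelope position. Up to exponentially small errors, $\partial_x^{-1}Y'$ is obtained by multiplying the two-scale profile of the wave by $\kappa^{-1}\zeta/(n+\zeta)$. Hence $\|(f,g)\|_{X^*}$ is $O(\epsilon^{1/2})$ for $Y$ and $O(\epsilon^{3/2})$ for $Y'$. To leading order $Ph=2c_0K_\kappa Pg$. Up to a common sign, the envelopes of $Ph$ are
$$\frac{2c_0K_\kappa A\epsilon}{\kappa}\,{\rm sech}\quad\text{for }Y,\qquad-i\,\frac{2c_0K_\kappa A\epsilon^2}{\kappa}\,{\rm sech}'\quad\text{for }Y'.$$
The identities $L_+({\rm sech}\,x+x\,{\rm sech}'x)=-2\,{\rm sech}\,x$ and $L_-(x\,{\rm sech}\,x)=-2\,{\rm sech}'x$ give
$$\langle L_+^{-1}{\rm sech},{\rm sech}\rangle=-\tfrac12,\qquad\langle L_-^{-1}{\rm sech}',{\rm sech}'\rangle=\tfrac12 .$$
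With $\mu_1=c_0^2K_\kappa^2/(4Q\kappa^3)$, Lemma 3 yields $\mu(Y,Y)\sim-\mu_1/\epsilon$, $\mu(Y',Y')\sim\mu_1\epsilon$ and $\mu(Y,Y')=o(1)$. Thus, in the basis $(Z_0,Y)$,
$$
\mu(Z_0,Z_0)\sim-\mu_1/\epsilon,\qquad\det\mu\sim-\mu_1^2 . \tag{16}
$$

**Step 4: the unstable eigenvalue.** Assume that $\Theta\cos\phi<0$, so that $j<0$. Put $\lambda_0^2=|j|/(\mu_1\epsilon)$. Then $\lambda_0$ is asymptotic to the right side of (3). For $\lambda\in[\lambda_0/2,2\lambda_0]$, consider on $\mathcal X$ the symmetric form and the norm
$$B_\lambda(Z,Z')=\langle\mathcal HZ,Z'\rangle+\lambda^2\mu(Z,Z'),\qquad\|Z\|_\lambda=\|Z\|_X+\lambda\|\mathcal J^{-1}Z\|_{X^*}.$$
Suppose that $Z\neq0$ lies in the kernel of $B_\lambda$, and put $Z'=\lambda\mathcal H^{-1}\mathcal J^{-1}Z$. Then $\mathcal J\mathcal HZ'=\lambda Z$. Testing with $\mathcal J$ applied to even Schwartz functions gives $\mathcal J\mathcal HZ=\lambda Z'$. So $Z+Z'$ is an eigenvector of (1).

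The operator $\mathcal J^{-1}$ is singular at $k=0$, because long waves produce continuous spectrum through $\lambda=0$. To control this singularity, call $G\in X$ *regular* if $\|G\|_X$ and $\sup_{|k|\le\kappa/4}|\hat G|$ are $O(\epsilon^{-C})$. Splitting at $|k|=\lambda^{2/3}$, we obtain for regular $G$
$$
\lambda|\langle\mathcal J^{-1}Z,G\rangle|\lesssim\epsilon^{-C}\lambda^{1/3}\|Z\|_\lambda . \tag{17}
$$

Every term of $L-m$, $T-c\mathcal K_0$, $T^*-c\mathcal K_0$ and $\mathcal K-\mathcal K_0$ contains a factor $\eta_*\in H^1$. By (4) and the Cauchy–Schwarz inequality, these operators produce functions with locally bounded Fourier transforms. Also $m\gtrsim1$ on $|k|\le\kappa/4$. The equation $J'(\eta_*)=0$ then shows that $(\eta_*,q_*)$ is regular, and (15) shows that $\mathcal H^{-1}\mathcal J^{-1}Z_0$ and $\mathcal H^{-1}\mathcal J^{-1}Y$ are regular. So is $(e,Te)$, where $e$ is the normalized even eigenfunction of $L$ with negative eigenvalue.

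By (15) and Lemma 3, for some $c_1>0$,
$$\mu(Z,Z)\ge c_1\|\mathcal J^{-1}Z\|_{X^*}^2-C\epsilon^{-C}\langle\mathcal J^{-1}Z,(e,Te)\rangle^2 .$$
Since $\lambda$ is exponentially small, (14) and (17) give $B_\lambda(Z,Z)\gtrsim\epsilon^2\|Z\|_\lambda^2$ on $\mathcal X\cap X'$. By (13) and (17),
$$|B_\lambda(Z_0,Z)|+|B_\lambda(Y,Z)|\lesssim\epsilon^{-C}(\delta+\lambda^{4/3})\|Z\|_\lambda\lesssim\epsilon^{-C}\delta\|Z\|_\lambda .$$
We may therefore eliminate the component in $\mathcal X\cap X'$. The reduced matrix is continuous in $\lambda$ and equals
$${\rm diag}(0,j)+\lambda^2\mu+O(\epsilon^{-C}\delta^2).$$
By (16), its determinant is $\mu_1^2\lambda^2\big(\lambda_0^2-\lambda^2+o(\lambda_0^2)\big)$. It vanishes at some $\lambda\sim\lambda_0$, which proves (3).

**Step 5: there are no other unstable eigenvalues.** Let $Z_1=\mathcal H^{-1}\mathcal J^{-1}Z_0$. This is a generalized eigenvector for $\lambda=0$, and $\langle\mathcal HZ_1,Z_1\rangle<0$ by (16). Since $\mathcal J$ is skew, the generalized eigenvectors with ${\rm Re}\,\lambda>0$ span an $\mathcal H$-isotropic space that is $\mathcal H$-orthogonal to $Z_1$. Together with $Z_1$, they span a nonpositive subspace that meets $\ker\mathcal H$ trivially. Its dimension is at most the Morse index found in Step 2. The total unstable multiplicity is therefore zero if $j>0$ and at most one if $j<0$. $\square$

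## 4 Proofs of Propositions 1 and 2

Both propositions rest on the sign of $\theta(0)$. At $\kappa=0$, equation (5) reads
$$p(n+\zeta)U_n=\tfrac32\chi\,(U*U)_n,$$
and all its coefficients are nonnegative.

*Proof of Proposition 1.* Let $\mathcal U_n=\lim_{\epsilon\to0}e^{a\zeta}U_n$ at $\kappa=0$. These limits exist by the proof of Lemma 2 and are supported in $[0,\frac23]$. They solve the same equation with $p(\xi)=(\xi^2-1)^2/45$. By Lemma 1, $\mathcal U_{\pm1}(0+)=\sqrt{2/\gamma}>0$.

After the other modes are eliminated, $p(\pm1+\zeta)\,\mathcal U_{\pm1}(\zeta)$ is a uniformly convergent sum of integrals over the simplices $\{\zeta_i>0,\ \sum\zeta_i=\zeta\}$. The kernels are positive and continuous. Hence $\mathcal U_{\pm1}$ are continuous on $(0,\frac23]$, and neither can have a first zero. Thus $\mathcal U_{\pm1}>0$ there, and $\mathcal U_n\ge0$ for all $n$.

On the set $\{\zeta_1+\zeta_2+\zeta_3=1\}$, consider the symmetric positive measure
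$$
d\omega=\sum_{n_1+n_2+n_3=-1}\mathcal U_{n_1}(\zeta_1)\,\mathcal U_{n_2}(\zeta_2)\,\mathcal U_{n_3}(\zeta_3)\,d\zeta_1d\zeta_2 ,
$$
and denote its total mass by $|\omega|$. By the definition of $F_1$,
$$
-\theta(0)=\pi\sum_{n+n'=-1}\int_{1/3}^{2/3}p(n+\zeta)\,\mathcal U_n(\zeta)\,\mathcal U_{n'}(1-\zeta)\,d\zeta-\pi|\omega| .
$$
Since $p(n+\zeta)=p(n'+1-\zeta)$, the summed integrand is symmetric about $\zeta=1/2$. On $\zeta>1/2$ we use the equation for $\mathcal U_{n'}(1-\zeta)$. The first term then becomes $3\pi\,\omega\{\zeta_1>\frac12\}$. The three sets $\{\zeta_i>\frac12\}$ are disjoint and have equal measure. Therefore
$$
\theta(0)=\pi\,\omega\{\zeta_1,\zeta_2,\zeta_3\le\tfrac12\}>0 , \tag{18}
$$
where strict positivity comes from the term $(n_1,n_2,n_3)=(1,-1,-1)$.

By continuity, $\theta(\kappa)>0$ for small $\kappa$, that is, for $b$ near $1/3$. The assertion about the zeros follows from analyticity. $\square$

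*Proof of Proposition 2.* In the frame of the wave, the equation is $u_t=\partial_xF'(u)$, with $F$ taken at $\kappa=0$. Lemmas 1 and 2 include this case, and $\theta(0)>0$ by (18). The elevation wave corresponds to $\phi=\pi$.

Lemma 3 and Steps 1–5 apply with the second component deleted. We take $\mathcal J=\partial_x$, $\mathcal H=L=F''(u)$ and $h=\partial_x^{-1}Z$. The carrier wave number is one, and the spaces $H^{\pm1}$ and $H^2$ are replaced by $H^{\pm2}$ and $H^4$. The constants become $\sigma=4/45$ and $Q=855/64$, and the factor $2c_0K_\kappa$ in Step 3 becomes one. Hence $\mu_1=1/(16Q)$ and $j\sim2\theta(0)e^{-a}\cos\phi$. This gives the claim with $C_0^2=855\,\theta(0)/2$. $\square$

## 5 Conclusion

For all Bond numbers in $(0,1/3)$ outside a discrete set, we have shown that exactly one of the two small wave-packet solitary waves has an unstable eigenvalue, and we have found its exponentially small size. Near $b=1/3$, and for the fifth-order KdV equation, the unstable wave is the wave of elevation.

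We expect that $\Theta(b)>0$ on all of $(0,1/3)$, but we have not proved this. The water-wave symbols change sign when $\kappa>0$, so the argument leading to (18) does not apply directly. The proof of Lemma 2 expresses $\Theta$ through a Volterra equation on $(0,\frac23]$ with no small parameter, which may be suitable for validated computation. Infinite depth is also not covered, because the symbol $|k|$ is not smooth at the origin and the expansion of $\Gamma$ acquires an even first-order term. Finally, our results are spectral, and the nonlinear evolution of the unstable wave remains to be described.
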